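\documentclass[a4paper, 12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title{The Bernstein problem for multivalued solutions to the minimal surface equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the critical dimension in the Bernstein problem for multivalued minimal graphs is four, rather than eight. If $n \leq 3$, every $C^{1,\mu}$ $q$-valued solution to the minimal surface equation on $\R^n$ consists of $q$ affine functions. If $n \geq 4$, there are nonaffine solutions on $\R^n$ for all large $q$. The gradients of these examples can be made to grow more slowly than any given power, whereas solutions with bounded gradient are affine in every dimension. We also prove that two-valued solutions on $\R^4$ are affine, so that in the critical dimension the answer depends on the number of sheets.
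\end{abstract}

\section{Introduction}

In~\cite{SW1}, Simon and Wickramasekera used a rotational symmetry to produce stable branched minimal hypersurfaces as graphs of $C^{1,\mu}$ multivalued functions. Krummel~\cite{Krummel} carried this over to general elliptic equations and systems, and Franceschini, Mazzeo and Minter~\cite{FMM} obtained graphs with stratified branch sets. These graphs lie over balls or cylinders. For single-valued functions defined on all of $\R^n$, solutions to the minimal surface equation are affine if $n \leq 7$~\cite{Simons} and need not be if $n \geq 8$~\cite{BDG}. The proof for $n \leq 7$ rests on Simons' classification of stable cones, which does not allow branch points.

Several Bernstein theorems are nevertheless known for multivalued solutions. Rosales~\cite{Rosales} proved one for the two-valued minimal surface equation in the plane, and Hiesmayr~\cite{Hiesmayr} showed that two-valued solutions on $\R^3$ are affine. For an arbitrary number $q$ of sheets, Luchese~\cite{Luchese1} proved that entire solutions with sufficiently small gradient are affine; see also Stanbury~\cite{Stanbury}. In the other direction, Wang and Zhang~\cite{WZ} found a nonflat stable branched minimal cone in $\R^4$, which is not a graph.

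We determine exactly the dimensions in which the Bernstein theorem holds for every $q$. In Theorem~\ref{theorem1} we construct nonaffine entire solutions on $\R^4$, and in Theorem~\ref{theorem2} we show that there are none on $\R^n$ for $n \leq 3$. Theorem~\ref{theorem2} also extends Hiesmayr's theorem to $\R^4$ and, in codimension one, removes the smallness condition from Luchese's theorem. Our methods do not give the least $q$ for which there is an example on $\R^4$, and the two-valued problem remains open for $n = 5,6,7$.

To construct the examples, we impose the symmetry of~\cite{SW1} and~\cite{Krummel} in both factors of $\R^2 \times \R^2$. A symmetric $p^2$-valued solution then corresponds to a single-valued solution on the product of two flat cones of angle $2\pi p/(p+1)$. This space has no nonconstant affine functions, yet it is almost Euclidean when $p$ is large. By compactness arguments as $p \to \infty$, we show that the slope of an odd solution varies very slowly from scale to scale, and that odd solutions can be arbitrarily steep. Dimension four enters because the vertical line through the vertex has codimension three in the limiting hyperplane. The same threshold is known for rotationally symmetric spaces of nonnegative curvature from the work of Morgan~\cite{Morgan} and of Ding, Jost and Xin~\cite{DJX}. Those spaces are not locally flat and do not give hypersurfaces of Euclidean space.

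To prove rigidity, we first show that a tangent cone at infinity has only finitely many normal directions. We then show that the graph itself has no other normals. For this we use De Giorgi iteration for a function of the normal, as was done by Bellettini~\cite{Bellettini} near a hyperplane and by Wang and Zhang~\cite{WZ} near cones with a spine of dimension at least $n-2$. Our cones need not have such a spine. We obtain the required Caccioppoli inequality by adding a divergence to the stability inequality, and we find the test functions using the Hahn--Banach theorem.

\section{Preliminaries and statement of main results} \label{sec:preliminaries}

The following notation is used throughout.
\begin{enumerate}
\item[] $n \geq 2$ and $q \geq 1$ are integers.
\item[] $X = (x,t)$ is a point of $\R^{n+1} = \R^n \times \R$, and $e_{n+1} = (0,1)$ is the vertical direction.
\item[] $B_R$ is the open ball of radius $R$ about the origin in $\R^n$, and $B^{n+1}_R(X_0)$ is the open ball of radius $R$ about $X_0$ in $\R^{n+1}$.
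\item[] $\Sp^n$ is the unit sphere of $\R^{n+1}$, and $\mathcal{H}^k$ is Hausdorff measure.
\end{enumerate}
We refer to~\cite{GT} for standard elliptic theory, and to~\cite{GMT} for varifolds, minimizing boundaries, and Allard's compactness and regularity theorems.

Let $\mathcal{A}_q(\R^m)$ be the set of unordered $q$-tuples of points of $\R^m$, with repetitions allowed and with the metric
\[
\mathcal{G}(\{a_l\},\{b_l\}) = \min_{\sigma} \Big( \sum_{l=1}^q |a_l - b_{\sigma(l)}|^2 \Big)^{1/2},
\]
where $\sigma$ ranges over permutations. Let $\Omega \subseteq \R^n$ be open. A function $\tilde u : \Omega \to \mathcal{A}_q(\R)$ with $\tilde u(x) = \{a_l\}$ has derivative $D\tilde u(x) = \{P_l\} \in \mathcal{A}_q(\R^n)$ at $x$ if $\mathcal{G}(\tilde u(x+h),\{a_l + P_l \cdot h\}) = o(|h|)$. We write $\tilde u \in C^{1,\mu}(\Omega;\mathcal{A}_q(\R))$ if $D\tilde u$ exists everywhere and is locally H\"older continuous with exponent $\mu$.

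\begin{defn} \label{defn_solution}
A \emph{$q$-valued solution} on $\Omega$ is a function $\tilde u \in C^{1,\mu}(\Omega;\mathcal{A}_q(\R))$, for some $\mu \in (0,1)$, with the following property. There is a relatively closed set $\mathcal{B} \subset \Omega$ of Hausdorff dimension at most $n-2$ such that, near each point of $\Omega \setminus \mathcal{B}$, $\tilde u = \{u_1,\ldots,u_q\}$ for smooth functions $u_l$ satisfying
\begin{equation} \label{mse}
\op{div} \bigg( \frac{Du_l}{\sqrt{1+|Du_l|^2}} \bigg) = 0.
\end{equation}
We call $\tilde u$ \emph{entire} if $\Omega = \R^n$, and \emph{affine} if $\tilde u = \{u_1,\ldots,u_q\}$ on $\Omega$ for affine functions $u_l$.
\end{defn}

The graph of a $q$-valued solution is a stationary varifold, by Lemma~\ref{divergence_lemma} below. Conversely, a $C^{1,\mu}$ function with stationary graph satisfies Definition~\ref{defn_solution}, by~\cite{SW2} for $q = 2$ and by~\cite{Luchese1,Luchese2} in general. We will not use this converse.

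Our first result is that the Bernstein theorem fails in dimension four:

\begin{thm} \label{theorem1}
For every $\varepsilon > 0$ there is a $p_0$ such that for every integer $p \geq p_0$ there is a nonaffine entire $p^2$-valued solution $\tilde u$ on $\R^4 = \mathbb{C}^2$. One can take $\mathcal{B} = \{(z_1,z_2) : z_1z_2 = 0\}$, and
\[
\max_l |Du_l(x)| \leq C(1+|x|)^{\varepsilon} \quad \text{for all } x \in \R^4
\]
for some constant $C \in (0,\infty)$.
\end{thm}

By contrast, a single-valued entire solution whose gradient is $o(|x|)$ is affine in every dimension~\cite{EH}. Our second result shows that in Theorem~\ref{theorem1} the dimension cannot be lowered, the number of sheets cannot be two, and $\varepsilon$ cannot be zero:

\begin{thm} \label{theorem2}
An entire $q$-valued solution $\tilde u$ on $\R^n$ is affine in each of the following cases:
\begin{enumerate}
\item[(a)] $n \leq 3$;
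\item[(b)] $n = 4$ and $q = 2$;
\item[(c)] $D\tilde u$ is bounded.
\end{enumerate}
\end{thm}

For $q = 1$, case (c) is Moser's theorem~\cite{Moser}. The proof of case (b) uses Hiesmayr's regularity theorem for tangent cones at infinity and the area bound of Marques and Neves~\cite{MN}; we state both where they are needed. The other proofs use only classical results.

Adding constant sheets and dummy variables to the solutions in Theorem~\ref{theorem1}, we obtain:

\begin{cor}
Every entire multivalued solution on $\R^n$ is affine if and only if $n \leq 3$. There is a $q_0$ such that nonaffine entire $q$-valued solutions exist whenever $n \geq 4$ and $q \geq q_0$.
\end{cor}

Section~\ref{sec:elliptic} contains estimates used in both proofs. We prove Theorem~\ref{theorem1} in Sections~\ref{sec:cone} and~\ref{sec:existence}, and Theorem~\ref{theorem2} in Section~\ref{sec:rigidity}.

\section{Elliptic theory on multivalued minimal graphs} \label{sec:elliptic}

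Let $n \geq 3$ and let $\tilde u$ be a $q$-valued solution on $\Omega$. The local sheets $u_l$ are real analytic, so their germs form a covering space of $\Omega \setminus \mathcal{B}$. Repeating its components according to multiplicity, we get a $q$-sheeted covering $\pi : M \to \Omega \setminus \mathcal{B}$ and a smooth function $u$ on $M$ whose values on $\pi^{-1}(x)$ make up $\tilde u(x)$. What follows applies to any such pair $(M,u)$.

We regard $M$ as a minimal hypersurface immersed by $X = (\pi,u)$, with gradient $\nabla$ and Laplacian $\Delta$. We set
\[
v = \sqrt{1+|Du|^2}, \qquad \nu = (-Du,1)/v, \qquad w = \nu \cdot e_{n+1} = 1/v, \qquad A = d\nu.
\]
Thus $A$ is a trace-free symmetric endomorphism of $TM = T_{\nu}\Sp^n$. We have the usual identities
\begin{equation} \label{identities}
\Delta X = 0, \quad \op{div} A = 0, \quad \Delta \nu = -|A|^2\nu, \quad \Delta \log v = |A|^2 + |\nabla \log v|^2.
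\end{equation}
We first justify integration by parts across $\mathcal{B}$, which is not assumed to have zero capacity.

\begin{lemma} \label{divergence_lemma}
Let $K \subset \Omega$ be compact. Then $|A|^2$ is integrable over $\pi^{-1}(K)$. If $Y$ is a locally Lipschitz tangent vector field on $M$ that vanishes outside $\pi^{-1}(K)$ and satisfies $|Y| \leq C(1+|A|)$ and $|\op{div} Y| \leq C(1+|A|^2)$, then $\int_M \op{div} Y = 0$.
\end{lemma}

\begin{proof}
Given $\varepsilon > 0$, we can cover a neighborhood of $\mathcal{B} \cap K$ by finitely many nonoverlapping dyadic cubes $Q_i$, each meeting $\mathcal{B} \cap K$, whose sides $r_i$ satisfy $\sum r_i^{n-2+\mu/2} < \varepsilon$. The partition of unity of~\cite[Lemma 3.1]{HP} consists of functions $\psi_i \in C_c^{\infty}(\frac32 Q_i)$ with $|D^k\psi_i| \leq C(n,k) r_i^{-k}$, such that $\psi = \sum \psi_i$ takes values in $[0,1]$ and equals $1$ on $\bigcup Q_i$. As $\varepsilon \downarrow 0$, $\psi \to 0$ pointwise off $\mathcal{B}$.

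For $\zeta \in C_c^{\infty}(\Omega)$, the identity $\Delta X = 0$ gives
\begin{gather*}
I(\zeta) := \int_M v \, \Delta \zeta = \int_{\Omega} \Theta^{jk} D_{jk}\zeta \, dx, \\
\text{where} \quad \Theta^{jk} = \sum_{l=1}^q \big( (1+|Du_l|^2)\delta_{jk} - D_ju_l D_ku_l \big).
\end{gather*}
The functions $\Theta^{jk}$ are single-valued and locally $C^{0,\mu}$ on all of $\Omega$, and subtracting constants from them does not change $I$. Hence, locally uniformly in $\Omega$,
\begin{equation} \label{I_bound}
|I(\zeta)| \leq C r^{n+\mu} \sup |D^2\zeta| \quad \text{if } \op{spt} \zeta \text{ has diameter at most } r.
\end{equation}
By (\ref{identities}), $\Delta v \geq |A|^2$. So if $\zeta \geq 0$ is supported in $K$,
\[
\int_M |A|^2 (1-\psi)\zeta \leq I((1-\psi)\zeta) \leq I(\zeta) + C \sum r_i^{n-2+\mu}.
\]
Letting $\varepsilon \downarrow 0$ gives $\int_M |A|^2 \zeta \leq I(\zeta)$. As $K$ is arbitrary, (\ref{I_bound}) now shows that the integral of $|A|^2$ over the part of $M$ above a ball of radius $r$ is at most $Cr^{n-2+\mu}$, locally uniformly in $\Omega$. By the Cauchy--Schwarz inequality,
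\[
\Big| \int_M (1-\psi) \op{div} Y \Big| \leq \sum_i \int_M |Y| |\nabla \psi_i| \leq C \sum_i r_i^{n-2+\mu/2} \leq C\varepsilon,
\]
and we let $\varepsilon \downarrow 0$.
\end{proof}

In particular, $M$ defines a stationary integral varifold. Call a function $f$ on $M$ \emph{admissible} if it is bounded and locally Lipschitz, vanishes outside $\pi^{-1}(K)$ for a compact set $K \subset \Omega$, and satisfies $|\nabla f| \leq C(1+|A|)$. For admissible $f$ we have
\begin{align}
\int_M |A|^2 f^2 &\leq \int_M |\nabla f|^2, \label{stability} \\
\Big( \int_M |f|^{2n/(n-2)} \Big)^{(n-2)/n} &\leq C(n) \int_M |\nabla f|^2. \label{sobolev}
\end{align}
For (\ref{stability}), apply Lemma~\ref{divergence_lemma} to $f^2 \nabla \log v$. For (\ref{sobolev}), apply the Michael--Simon inequality~\cite{MS} to $(1-\psi)|f|^{2(n-1)/(n-2)}$ and use $\int_M |\nabla \psi| \to 0$.

Next take $Y = \phi(x) \max\{-T,\min\{t,T\}\} \nabla t$, where $0 \leq \phi \in C_c^1(\Omega)$ and $T > 0$. We have $|\nabla t|^2 = 1-w^2 \geq 1-w$ and $|\nabla \phi \cdot \nabla t| \leq w|D\phi|$, and $w$ times the area element is $dx$. Hence
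\begin{equation} \label{area}
\int_{M \cap \{|t| < T\}} \phi \leq q \int_{\Omega} (\phi + T|D\phi|) \, dx.
\end{equation}
For an entire solution, the area of $M \cap B^{n+1}_R(0)$ is therefore at most $C(n)qR^n$.

We will use De Giorgi iteration in the following form; compare~\cite{Bellettini}.

\begin{lemma} \label{degiorgi_lemma}
Let $B = B^{n+1}_R(X_0) \subset \subset \Omega \times \R$ and $-4 \leq s_0 < s_1 \leq 4$. Let $f$ be a locally Lipschitz function on $M \cap B$ with $|f| \leq 4$ and $|\nabla f| \leq |A|$. Suppose that
\begin{equation} \label{caccioppoli}
\int_M \phi^2 (f-s)_+ |A|^2 \leq \Lambda \int_{\{f > s\}} |\nabla \phi|^2
\end{equation}
for all $s \in [s_0,s_1]$ and $\phi \in C_c^1(B)$. There is an $\varepsilon = \varepsilon(n,\Lambda,s_1-s_0) > 0$ such that if $\{f > s_0\}$ has area at most $\varepsilon R^n$, then $f \leq s_1$ on $M \cap B^{n+1}_{R/2}(X_0)$.
\end{lemma}

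\begin{proof}
Scale so that $R = 1$. Let $\tau_k = s_1 - 2^{-k}(s_1-s_0)$, and let $m_k$ be the area of the part of $\{f > \tau_k\}$ in the ball of radius $2^{-1} + 2^{-k-1}$ about $X_0$. Apply (\ref{sobolev}) to $\phi (f-\tau_k)_+^{3/2}$, where $\phi$ cuts off between the $k$-th ball and the next. By (\ref{caccioppoli}), $m_{k+1}^{(n-2)/n} \leq C \, 32^k m_k$. Thus $m_k \to 0$ if $m_0$ is small enough.
\end{proof}

\section{Solutions to the minimal surface equation on a cone} \label{sec:cone}

In this section and the next, $n = 4$. We write $x = (z_1,z_2)$ with $z_k = r_ke^{i\theta_k}$, and $S = \{z_1z_2 = 0\}$. For $a > 0$ let
\[
g_a = \sum_{k=1}^2 \big( dr_k^2 + a^2r_k^2 \, d\theta_k^2 \big).
\]
This metric is flat off $S$ and bi-Lipschitz to the Euclidean metric $g_1$. From now on
\[
a = \frac{p}{p+1} \quad \text{for an integer } p \geq 2,
\]
so that $\frac49 g_1 \leq a^2 g_1 \leq g_a \leq g_1$. By a \emph{$g_a$-solution} on $B_R$ we mean a single-valued, locally Lipschitz, weak solution $u$ to (\ref{mse}), where the gradient, norm and divergence are those of $g_a$. It is smooth off $S$, and $r^{-1}u(rx)$ is a $g_a$-solution on $B_{R/r}$. We let $M$ be the graph of $u$ over $B_R \setminus S$ and define $v$, $\nu$, $w$, $A$ using the metric $g_a + dt^2$.

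There are logarithmic cutoff functions $\chi_{\tau}$ that vanish near $S$, tend to $1$ off $S$, and satisfy $\int_{B_R} |D\chi_{\tau}|^2 \to 0$ as $\tau \downarrow 0$. It follows in the usual way that $S$ is removable for bounded solutions of uniformly elliptic linear equations in divergence form. The same holds for any submanifold of codimension two.

The first lemma passes from $g_a$-solutions to multivalued solutions. It is the mechanism of~\cite{SW1} and~\cite{Krummel}, applied in two variables at once.

\begin{lemma} \label{lift_lemma}
Let $u$ be a $g_a$-solution on $B_R$, $R \leq \infty$. Let $\Phi_m : \R^4 \to \R^4$ be the map that multiplies $\theta_1$ and $\theta_2$ by $m$. Then
\[
\tilde u(y) = \{ u(\Phi_{p+1}(x)) : \Phi_p(x) = y \}, \qquad y \in B_R \setminus S,
\]
extends to a $p^2$-valued solution on $B_R$ with $\mathcal{B} = S$, and $\tilde u$ is affine only if $u$ is constant. Moreover, $v$ extends continuously to $B_R$, $v(0) = 1$, and $\sup_{B_r} v = \sup_{\partial B_r} v$ for $r < R$.
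\end{lemma}

\begin{proof}
We have $\Phi_{p+1}^* g_a = g_p = \Phi_p^* g_1$. Thus $\hat u = u \circ \Phi_{p+1}$ solves (\ref{mse}) in the local coordinates $y = \Phi_p(x)$ on $B_R \setminus S$. Let $P = (P_1,P_2) : B_R \setminus S \to \mathbb{C}^2$ be its gradient in these coordinates. Each real component $P \cdot \xi$ is locally bounded in $B_R$ and solves the divergence form equation whose coefficient matrix in the coordinates $y$ is
\[
(1+|P|^2)^{-1/2} \big( I - (1+|P|^2)^{-1} P \otimes P \big).
\]
In the coordinates $x$ this equation is locally uniformly elliptic in $B_R$, so it holds across $S$. Hence $P \cdot \xi$ satisfies the maximum principle, and $P$ is locally H\"older continuous by the De Giorgi--Nash theorem.

The function $\hat u$ is invariant under $\theta_k \mapsto \theta_k + 2\pi/(p+1)$. This map rotates $P_k$ through the angle $2\pi a$, so $P_k = 0$ on $\{z_k = 0\}$. In particular $P(0) = 0$, and the assertions about $v$ follow. The coefficient matrix is the identity at the origin. At a point where $z_1 = 0 \neq z_2$, it becomes a multiple of the identity after a real linear change of the second complex coordinate of $y$, and similarly where $z_2 = 0 \neq z_1$. Since the coefficients are continuous, the H\"older exponent $\mu$ of $P$ can be taken to depend only on $p$.

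A segment $[y,y']$ that misses $S$ has $p^2$ lifts under $\Phi_p$, each of Euclidean length at most $|y-y'|$. Comparing $\hat u$ and $P$ along the lifts gives, locally uniformly,
\begin{gather*}
\mathcal{G}(D\tilde u(y),D\tilde u(y')) \leq C|y-y'|^{\mu}, \\
\mathcal{G}\big(\tilde u(y'),\{u_l(y) + Du_l(y) \cdot (y'-y)\}\big) \leq C|y-y'|^{1+\mu}.
\end{gather*}
These estimates extend to all $y,y'$ by continuity, so $\tilde u \in C^{1,\mu}$. If $\tilde u$ is affine, the continuous function $P$ takes finitely many values, and hence $P \equiv P(0) = 0$.
\end{proof}

The graph of $\hat u$ is a finite Riemannian covering of $M$. Therefore Lemma~\ref{divergence_lemma} and (\ref{stability}) hold on $M$. Next we solve the Dirichlet problem.

\begin{lemma} \label{dirichlet_lemma}
Let $R < \infty$.
\begin{enumerate}
\item[(i)] Suppose that $u,u'$ are bounded smooth solutions on $B_R \setminus S$, for the metric $g_a$ or for $g_1$, and that $\limsup (u-u') \leq 0$ at each point of $\partial B_R \setminus S$. Then $u \leq u'$.
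\item[(ii)] For each $\varphi \in C^0(\partial B_R)$ there is a bounded $g_a$-solution on $B_R$ that attains the values $\varphi$ continuously on $\partial B_R \setminus S$. Its interior gradient bounds and its modulus of continuity at points of $\partial B_R \setminus S$ are independent of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), test the difference of the equations with $\chi_{\tau}(u-u'-\varepsilon)_+$, where $\varepsilon > 0$. Since $Du/v$ and $Du'/v'$ are bounded, letting $\tau \downarrow 0$ gives
\[
\int_{\{u-u' > \varepsilon\}} \Big( \frac{Du}{v} - \frac{Du'}{v'} \Big) \cdot (Du - Du') = 0.
\]
Thus $(u-u'-\varepsilon)_+$ is constant on the connected set $B_R \setminus S$, and so it vanishes.

For (ii), take $R = 1$. Choose a smooth nondecreasing function $\ell(r)$ with $\ell = a$ near $0$, $\ell = 1$ for $r \geq \tau$, and $r\ell' \leq \ell/2$. The metric
\[
g^{\tau} = \sum_{k=1}^2 \big( \ell(r_k)^2 dr_k^2 + a^2r_k^2 \, d\theta_k^2 \big)
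\]
is smooth on $\R^4$, and its two factors have Gauss curvature $\ell'/(r\ell^3) \geq 0$. The Hessian of $|x|^2$ has eigenvalues $2/\ell^2$ and $2(1-r\ell'/\ell)/\ell^2$, which lie in $[1,5]$. So $B_1$ is a strictly convex domain in a manifold of nonnegative curvature. On such a domain the Dirichlet problem for the minimal surface equation is solvable for all continuous data~\cite{Spruck}. Let $u$ be the solution for $g^{\tau}$ and $\varphi$, so that $|u| \leq m = \sup |\varphi|$.

We bound its gradient by Korevaar's method~\cite{Korevaar}. Fix $r < 1$ and put
\[
\kappa = \frac{1-r^2}{4m+4}, \qquad k = \frac{80}{\kappa^2}, \qquad \phi = 1 - |x|^2 + \kappa(u-m-1).
\]
Then $\phi \leq 1$, $\phi < 0$ on $\partial B_1$, and $\phi \geq (1-r^2)/2$ on $B_r$. On the graph, $\Delta w \leq 0$ because the curvature is nonnegative, and $\Delta \phi \geq -20$. At a maximum point of $(e^{k\phi}-1)_+/w$ we therefore have $\Delta e^{k\phi} \leq 0$, so that $|\nabla \phi| \leq \kappa/2$. But $|\nabla \phi| \geq \nabla \phi \cdot \nabla u \geq \kappa(1-w^2) - 3w$. Hence $w \geq \kappa/8$ at that point, and $v \leq C(m,r)$ on $B_r$.

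A subsequence of these solutions converges as $\tau \downarrow 0$, locally uniformly and smoothly off $S$, to a $g_a$-solution. Near a point of $\partial B_1 \setminus S$ we have $g^{\tau} = g_a$ for small $\tau$. There the metrics $g_a$ are uniformly smooth and $\partial B_1$ is uniformly convex, so the usual local barriers~\cite[Chapter 14]{GT} give a modulus of continuity independent of $\tau$ and $p$.
\end{proof}

We now let $p \to \infty$.

\begin{lemma} \label{compactness_lemma}
On the graph of a $g_a$-solution, (\ref{sobolev}) and Lemma~\ref{degiorgi_lemma} hold with constants independent of $p$.

Suppose that $a_j \to 1$, $R_j \to R \in (0,\infty]$, and $u_j$ is a $g_{a_j}$-solution on $B_{R_j}$. After passing to a subsequence, the sets $E_j = \{t < u_j(x)\}$ converge in $L^1_{\rm loc}$ to a set $E$ that minimizes Euclidean perimeter in $B_R \times \R$ and has smooth boundary $\Sigma$. The graphs $M_j$ converge to $\Sigma$ locally in Hausdorff distance, as measures, and smoothly with multiplicity one off $S \times \R$. If $R = \infty$ and $\Sigma \neq \emptyset$, then $E$ is a half-space.
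\end{lemma}

\begin{proof}
Extend $\nu$ to $B_R \times \R$ independently of $t$, and contract it with the volume form of $g_a + dt^2$. The resulting $4$-form is weakly closed, is smooth off $S \times \R$, has Euclidean comass at most $1$, and restricts to the area form of $M$. Mollifying it, we find that
\begin{equation} \label{quasimin}
a^4 \mathcal{H}^4(U) \leq \mathbf{M}(T)
\end{equation}
whenever $U$ is a compact piece of the graph and $T$ is an integral current compactly supported in $B_R \times \R$ with $\partial T = \partial U$. Here $\mathbf{M}$ is Euclidean mass. The isoperimetric inequality for currents now gives $\mathcal{H}^4(U) \leq C\mathcal{H}^3(\partial U)^{4/3}$. The coarea formula and a cutoff near $S$ then give (\ref{sobolev}), and Lemma~\ref{degiorgi_lemma} follows as before.

By (\ref{quasimin}), $E_j$ minimizes perimeter up to the factor $a_j^{-4}$, which tends to $1$. The standard comparison arguments for minimizing boundaries therefore give uniform upper and lower density bounds, a minimizing limit $E$, and convergence of the boundaries in Hausdorff distance and as measures. Minimizing boundaries in $\R^5$ are smooth, and entire ones are hyperplanes~\cite{Simons}. Off $S \times \R$ the metrics converge smoothly, so Allard's theorem gives smooth convergence there.
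\end{proof}

Let $N = (N_1,N_2,N_3) \in \mathbb{C} \times \mathbb{C} \times \R$ be the outer unit normal of $E$, and let $\Gamma = \{0\} \times \R$ be the vertical axis. Call $X_0 \in \Sigma \setminus \Gamma$ \emph{transverse} if either $X_0 \notin S \times \R$, or $z_k(X_0) = 0$ and $|N_k(X_0)| < 3/4$ for one of $k = 1,2$.

\begin{lemma} \label{local_harnack_lemma}
There is an absolute constant $C_1 \geq 1$ with the following property. In the setting of Lemma~\ref{compactness_lemma}, each transverse point has a neighborhood $U$ such that
\[
\sup_{M_j \cap U} w_j \leq C_1 \inf_{M_j \cap U} w_j \quad \text{for all large } j.
\]
\end{lemma}

\begin{proof}
Suppose that $z_1(X_0) = 0$. Near $X_0$, replace $z_2$ by a branch of $r_2e^{ia_j\theta_2}$. These changes of coordinates converge smoothly to the identity. In the new coordinates the ambient space is the product of a two-dimensional cone and Euclidean $\R^3$. Let $e \in \R^3$ be the unit vector in the direction of $(N_2,N_3)$ at $X_0$. Then $e$ is parallel, and $N \cdot e > 1/2$ on $\Sigma \cap \overline{B}$ for a small ball $B$ about $X_0$.

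The function $\eta = \nu_j \cdot e$ satisfies $\Delta \eta = -|A|^2\eta$ on $M_j \cap B$. For $k \in [1/4,1/2]$ let $F = (k-\eta)_+$, so that $\Delta F + |A|^2F = k|A|^2$ where $F > 0$. Apply (\ref{stability}) to $\phi F$ and Lemma~\ref{divergence_lemma} to $\phi^2F\nabla F$. This gives
\[
k \int_{M_j} \phi^2 F |A|^2 \leq \int_{M_j} F^2 |\nabla \phi|^2 \quad \text{for } \phi \in C_c^1(B).
\]
By Lemma~\ref{compactness_lemma}, the area of $\{\eta < 1/2\}$ tends to zero. Lemma~\ref{degiorgi_lemma}, with $f = -\eta$, shows that $\eta \geq 1/4$ in the concentric ball of half the radius for large $j$.

In that ball the Euclidean unit normal of $\partial E_j$ also has component at least $1/4$ along $e$. So the characteristic function of $E_j$ is monotone in a fixed cone of directions about $e$. It follows that in a fixed neighborhood of $X_0$, $\partial E_j$ is a graph over a ball in $e^{\perp}$ with Lipschitz constant at most $4$. The function $w_j/\eta$ is positive and bounded, and solves
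\[
\op{div}\big(\eta^2 \nabla (w_j/\eta)\big) = 0 \quad \text{on } M_j.
\]
In the coordinates of $e^{\perp}$ this equation is uniformly elliptic with absolute constants, and the plane $\{z_1 = 0\}$ is removable. Moser's Harnack inequality~\cite{Moser} gives the conclusion.

The case $z_2(X_0) = 0$ is the same. If $X_0 \notin S \times \R$, we use flat coordinates and $e = N(X_0)$.
\end{proof}

We will use Lemma~\ref{local_harnack_lemma} as follows. Let $\Sigma' \subseteq \Sigma$ be a connected open set of transverse points. It meets $S \times \R$ in a submanifold of codimension two. Let $\lambda_j$ be comparable to $w_j(X_j)$, where $X_j \in \overline{M_j}$ converges to a point of $\Sigma'$. Then $w_j/\lambda_j$ is locally bounded above and below near $\Sigma'$. After passing to a subsequence,
\begin{equation} \label{jacobi_limit}
w_j/\lambda_j \to \omega \text{ smoothly off } S \times \R, \qquad \omega > 0, \quad \Delta \omega + |A|^2\omega = 0 \text{ on } \Sigma'.
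\end{equation}
Here the equation holds across $S \times \R$ because $\omega$ is locally bounded.

Suppose in addition that $\Sigma'$ is obtained by removing $\Gamma$ from an open subset of $\Sigma$ that meets $\Gamma$ in an interval, and that $\omega \leq C|x|^{-\delta}$ locally near $\Gamma$ for some $\delta < 1$. Then $\omega$ \emph{extends smoothly across} $\Gamma$. Indeed, $\Gamma$ has codimension three in $\Sigma$. Cutting off a test function at distance $r$ from $\Gamma$ therefore produces an error $O(r^{1-\delta})$, so $\omega$ is a distributional solution.

\section{Existence of nonaffine entire solutions} \label{sec:existence}

In this section we prove Theorem~\ref{theorem1}. By Lemma~\ref{lift_lemma}, we need a nonconstant $g_a$-solution on $\R^4$ whose gradient grows slowly. We call $u$ \emph{odd} if
\[
u(z_2,z_1) = -u(z_1,z_2).
\]
By Lemma~\ref{dirichlet_lemma}, odd boundary data give an odd solution. Odd functions vanish on the diagonal $\{z_1 = z_2\}$. We fix the unit vector $x_0 = (1,1)/\sqrt2 \in \mathbb{C}^2$ on the diagonal, and constants
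\[
C_0 = 2C_1^2, \qquad K > C_0^2, \qquad \delta = \frac{\log C_0}{\log K} < \frac12.
\]
The main point of the next lemma is that $C_0$ does not depend on $K$.

\begin{lemma} \label{harnack_lemma}
There are $L > 1$ and $p_1$, depending on $K$, such that the following holds. If $p \geq p_1$ and $u$ is an odd $g_a$-solution on $B_R$, then
\begin{equation} \label{harnack}
C_0^{-1} v(x) \leq v(x') \leq C_0 v(x)
\end{equation}
whenever $0 < |x|/K \leq |x'| \leq |x| \leq R/L$ and $|u(x) - u(x')| \leq |x|$.
\end{lemma}

\begin{proof}
Suppose that the lemma fails for odd solutions $u_j$ on $B_{R_j}$, with $p_j \to \infty$ and $L_j \to \infty$. Call $x$ \emph{bad} for $u_j$ if there is an $x'$ such that the pair $x,x'$ satisfies the hypotheses but not (\ref{harnack}). Since $v_j$ is continuous at the origin, the bad points stay away from the origin. Choose a bad point $x_j$ whose norm is at most twice the infimum, and rescale so that $|x_j| = 1$. Then $R_j \to \infty$ and $u_j$ has no bad points in $B_{1/2}$. Replacing $u_j$ by $-u_j$ if necessary, assume $t_j = u_j(x_j) \geq 0$.

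Apply Lemma~\ref{compactness_lemma} to $u_j - t_j$. The limit $E$ is a half-space. The map $(z_1,z_2,t) \mapsto (z_2,z_1,-t)$ takes $E_j = \{t < u_j - t_j\}$ to $\{t > u_j + t_j\}$, which is disjoint from $E_j$. So it takes $E$ to a half-space disjoint from $E$, and hence it takes $N$ to $-N$. Thus $N_2 = -N_1$ and $|N_1| = |N_2| \leq 1/\sqrt2 < 3/4$. Every point of the connected set $\Sigma' = \Sigma \setminus \Gamma$ is therefore transverse. By (\ref{jacobi_limit}), with $\lambda_j = w_j(x_j)$, we get a positive harmonic function $\omega$ on $\Sigma'$.

We claim that $\omega$ is constant. If $N_3 > 0$, this holds because $w_j \to N_3$ off $S \times \R$. If $N_3 = 0$ and $\Sigma$ misses $\Gamma$, it holds by Liouville's theorem. In the remaining case $\Gamma \subset \Sigma$. Since there are no bad points in $B_{1/2}$,
\[
\omega(sx,t) \leq C_0 \, \omega(x,t) \quad \text{for } (x,t) \in \Sigma', \ |x| < 1/2, \ 1/K \leq s \leq 1.
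\]
Iterating, we get $\omega \leq C|x|^{-\delta}$ locally near $\Gamma$. So $\omega$ extends across $\Gamma$, and Liouville's theorem applies again.

Let $x_j'$ be the point paired with $x_j$. After passing to a subsequence, $(x_j,0)$ and $(x_j',u_j(x_j')-t_j)$ converge to points of $\Sigma'$. Apply Lemma~\ref{local_harnack_lemma} at these two points. Since $\omega$ is constant, both $w_j(x_j)/w_j(x_j')$ and its reciprocal are at most $C_1^2 + o(1) < C_0$. This contradicts the choice of $x_j$.
\end{proof}

Lemma~\ref{harnack_lemma} will prevent solutions from blowing up at a finite radius. We also need to prevent solutions on large balls from all being nearly constant near the origin.

\begin{lemma} \label{steep_lemma}
Let $\Lambda_p$ be the supremum of $v(x_0)$ over all odd $g_a$-solutions on $B_L$. Then $\Lambda_p = \infty$ for all sufficiently large $p$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda_j = \Lambda_{p_j}$ is finite for a sequence $p_j \to \infty$. By Lemma~\ref{dirichlet_lemma}, for each $m$ the solutions with boundary values $m \op{Re}(z_1-z_2)$ converge to this linear function, smoothly near $x_0$. Hence $\Lambda_j \to \infty$. Choose odd solutions $u_j$ on $B_L$ with $v_j(x_0) \geq \Lambda_j/2$. We will make the graphs nearly flat by rescaling, and then make them steeper by changing their boundary values.

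\medskip
\noindent \emph{Step 1: rescaling.} Let $\Sigma \subset B_L \times \R$ be the limit given by Lemma~\ref{compactness_lemma}. It contains the diagonal at height zero, so $N_2 = -N_1$ at the origin. Thus all points of $\Sigma \setminus \Gamma$ near the origin are transverse. By Lemma~\ref{harnack_lemma}, for each fixed $r \in (0,1]$ the numbers $w_j(rx_0)$ are comparable to $1/\Lambda_j$. So the nonnegative Jacobi field $N_3$ vanishes at $(rx_0,0)$. By the strong maximum principle, near the origin $\Sigma$ is the vertical cylinder over a smooth hypersurface through $0 \in \R^4$.

By (\ref{jacobi_limit}), $\Lambda_jw_j$ converges to a Jacobi field $\omega$ on $\Sigma \setminus \Gamma$ near the origin. Iterating (\ref{harnack}) along horizontal slices of $\Sigma$ gives $\omega \leq C|x|^{-\delta}$. Hence $\omega$ is smooth across $\Gamma$, and $\omega(rx_0,0)$ stays bounded as $r \downarrow 0$. We can therefore choose $r_j \downarrow 0$ so slowly that $\Lambda_jw_j(r_jx_0)$ is bounded. Replace $u_j$ by $r_j^{-1}u_j(r_jx)$. We now have odd solutions on balls whose radii tend to infinity, and
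\begin{equation} \label{lambda_bound}
\lambda_j := w_j(x_0) \leq C_2/\Lambda_j
\end{equation}
for a constant $C_2$ independent of $j$.

After passing to a subsequence, the new graphs $M_j$ converge to a hyperplane containing the diagonal. This hyperplane is vertical because $\lambda_j \to 0$, so we can write it as $\Pi \times \R$. Since $N_2 = -N_1$, the set $\Pi \cap S$ consists of two lines. By Lemma~\ref{harnack_lemma} and the claim in its proof, $w_j/\lambda_j \to 1$ off $S \times \R$.

Write $x = y - sN$ with $y \in \Pi$ and $s \in \R$. Over compact subsets of $(\Pi \setminus S) \times \R$, the part of $M_j$ with $|s| \leq 2$ is a graph $s = f_j(y,t)$, and $f_j \to 0$ smoothly. As $w_j = D_tf_j/|df_j - ds|$, we have
\begin{equation} \label{hodograph}
\lambda_j^{-1} D_tf_j \to 1 \quad \text{locally uniformly on } (\Pi \setminus S) \times \R.
\end{equation}
The function $f_j$ solves the minimal surface equation $\mathcal{M}_j(f_j) = 0$ for the metric $g_{a_j} + dt^2$ in these coordinates. The coefficients of $\mathcal{M}_j$ converge smoothly to the Euclidean ones, so its linearization at $f_j$ converges to the Laplacian of $\Pi \times \R$.

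\medskip
\noindent \emph{Step 2: new boundary values.} Fix $T > 1$ with $T^2 > 3C_2$, and let
\[
\beta(t) = t - (T - T^{-1})\sin(t/T).
\]
This is an odd increasing diffeomorphism of $\R$ with $|\beta(t) - t| \leq T$. Let $u_j'$ be the odd solution on $B_1$ with boundary values $\beta^{-1}(u_j)$, and let $M_j'$ be its graph. By Lemma~\ref{dirichlet_lemma}(i), $|u_j' - u_j| \leq T$. So $M_j'$ also converges to $\Pi \times \R$ in $B_1 \times \R$, and locally off $S \times \R$ it is a graph $s = f_j'(y,t)$ with $f_j' \to 0$ smoothly.

Consider a point $(x,t) = (y-sN,t)$ of $\overline{M_j'}$, with $(y,t)$ in a fixed compact subset of $(\Pi \setminus S) \times \R$. Then $s = f_j(y,t')$, where $t' = u_j(x)$. We have $|t' - t| \leq T$, and $t' = \beta(t)$ if $|x| = 1$. Define $h_j = (s - f_j(y,t))/\lambda_j$ at this point. By (\ref{hodograph}),
\begin{equation} \label{h_bounds}
|h_j| \leq T + o(1), \qquad \text{and} \qquad h_j = \beta(t) - t + o(1) \ \text{ if } |x| = 1.
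\end{equation}
In the interior, $h_j = (f_j' - f_j)/\lambda_j$. A subsequence therefore converges smoothly on $((\Pi \cap B_1) \setminus S) \times \R$ to a harmonic function $h$ with $|h| \leq T$. Being bounded, $h$ extends harmonically to $(\Pi \cap B_1) \times \R$.

We claim that $h$ has the boundary value $\beta(t_0) - t_0$ at each point $(y_0,t_0)$ with $|y_0| = 1$ and $y_0 \notin S$. Given $\varepsilon > 0$, choose a closed ball $U \subset (\Pi \setminus S) \times \R$ about $(y_0,t_0)$ on which $\beta(t) - t$ varies by less than $\varepsilon$. Set
\[
\Psi(y,t) = \beta(t_0) - t_0 + 2\varepsilon + k \Big( 1 - |y|^2 + \tfrac12|y-y_0|^2 + \tfrac12(t-t_0)^2 \Big),
\]
where $k > 0$ is so large that $\Psi > T+1$ on $\partial U \cap \{|y| \leq 1\}$. Note that $\Delta \Psi = -2k$.

Suppose that $h_j - \Psi$ has a positive maximum $c_j$ on the part of $\overline{M_j'}$ over $U$. By (\ref{h_bounds}), $c_j$ is bounded, and for large $j$ the maximum is attained at a point with $|x| < 1$ over the interior of $U$. There $M_j'$ touches the graph of $f_j + \lambda_j(\Psi + c_j)$ from the side of smaller $s$. At this point,
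\[
0 \leq \mathcal{M}_j\big(f_j + \lambda_j(\Psi + c_j)\big) = \lambda_j(\Delta \Psi + o(1)),
\]
which is impossible for large $j$. Hence $h \leq \Psi$ near $(y_0,t_0)$. The lower bound is proved in the same way, and the claim follows.

\medskip
\noindent \emph{Step 3: conclusion.} The excluded boundary points form four lines, which are polar sets in the four-dimensional space $\Pi \times \R$. By the maximum principle for bounded harmonic functions on a cylinder,
\[
h(y,t) = -(T - T^{-1}) \sin(t/T) \, \frac{\sinh(|y|/T)}{|y| \sinh(1/T)}.
\]
In particular,
\[
1 + D_th(y,0) \leq 1 - \frac{1 - T^{-2}}{T\sinh(1/T)} \leq 2T^{-2}.
\]
The point $(x_0/L,0)$ lies on both $M_j'$ and $\Pi \times \R$. Since $D_tf_j' = D_tf_j + \lambda_jD_th_j$, (\ref{lambda_bound}) and (\ref{hodograph}) give
\[
w_j'(x_0/L) \leq 3T^{-2}\lambda_j < 1/\Lambda_j
\]
for large $j$. Then $Lu_j'(x/L)$ is an odd solution on $B_L$ with $v(x_0) > \Lambda_j$, contrary to the definition of $\Lambda_j$.
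\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1}]
Choose $K$ so large that $2\delta/(1-2\delta) \leq \varepsilon$. Fix any $p$ for which Lemmas~\ref{harnack_lemma} and~\ref{steep_lemma} hold. For each integer $k \geq 1$ there is an odd solution on $B_L$ with $v(x_0) \geq 2C_0^k$. By (\ref{harnack}), $v(K^{-k}x_0) \geq 2$. Since $v(0) = 1$, we have $v(rx_0) = 2$ for some $r \in (0,K^{-k}]$. Rescaling, we obtain odd solutions $u_k$ on $B_{R_k}$ with
\[
R_k \geq LK^k, \qquad v_k(x_0) = 2.
\]

We claim that
\begin{equation} \label{growth}
v_k(x) \leq 2C_0^3\rho^{2\delta} \quad \text{if } 1 \leq |x| \leq \rho \leq R_k/L \text{ and } |u_k(x)| \leq \rho.
\end{equation}
By the maximum principle and oddness, $u_k$ takes the value $u_k(x)$ on every sphere $\partial B_r$ with $|x| \leq r \leq \rho$. Applying (\ref{harnack}) at most $1 + \log \rho/\log K$ times within this level set, we find $x' \in \partial B_{\rho}$ with $u_k(x') = u_k(x)$ and $v_k(x) \leq C_0\rho^{\delta}v_k(x')$. One more application gives $v_k(x') \leq C_0v_k(\rho x_0)$, since $u_k(\rho x_0) = 0$. Finally, applying (\ref{harnack}) along the diagonal gives $v_k(\rho x_0) \leq 2C_0\rho^{\delta}$. This proves (\ref{growth}).

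Given $r \geq 1$, let $\rho = (7C_0^3r)^{1/(1-2\delta)}$ and take $k$ so large that $\rho \leq R_k/L$. Suppose that $|u_k|$ reaches the value $\rho$ on $\partial B_r$. Follow an arc of a great circle from $rx_0$ to the first point at which it does so. By (\ref{growth}),
\[
\rho \leq 2\pi C_0^3 r\rho^{2\delta} < \rho,
\]
which is absurd. So (\ref{growth}) applies on all of $\partial B_r$, and by Lemma~\ref{lift_lemma},
\[
\sup_{B_r} v_k \leq 2C_0^3\rho^{2\delta} \leq Cr^{\varepsilon}.
\]
Since $u_k(0) = 0$, a subsequence of $u_k$ converges locally uniformly, and smoothly off $S$, to a $g_a$-solution $u$ on $\R^4$. It satisfies $v(x_0) = 2$ and $v \leq C(1+|x|)^{\varepsilon}$. The $p^2$-valued function given by Lemma~\ref{lift_lemma} has the required properties.
\end{proof}

\section{Rigidity of entire solutions} \label{sec:rigidity}

In this section we prove Theorem~\ref{theorem2}. By adding a dummy variable we may assume that $n \geq 3$, so that $n = 3$ in case (a). Let $M$ be as in Section~\ref{sec:elliptic}.

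By (\ref{area}), we can choose $R_j \to \infty$ such that the hypersurfaces $M_j = R_j^{-1}M$ converge as varifolds to a stationary integral cone $V$. We may also assume that the images of their area measures under $(X,\nu)$ converge to a measure $\hat V$ on $\R^{n+1} \times \Sp^n$. Thus $\hat V$ records $V$ together with its orientation. We let $H = \{\nu \in \Sp^n : \nu \cdot e_{n+1} \geq w_0\}$, where $w_0 = 0$ in cases (a) and (b) and $w_0 = \inf_M w > 0$ in case (c). The \emph{equator} is $\Sp^n \cap e_{n+1}^{\perp}$.

\begin{lemma} \label{blowdown_lemma}
In each case of Theorem~\ref{theorem2}, $\hat V$ is concentrated on $\R^{n+1} \times Z$ for a finite set $Z \subset H$. In case (b), $Z$ can be chosen to have at most four points on the equator.
\end{lemma}

\begin{proof}
Let $G = (2-w)^2/2$ and $\Phi = (1+|X|^2)^{1-n/2}$. By (\ref{identities}),
\[
\Delta G \geq |\nabla w|^2 + w|A|^2, \qquad \Delta \Phi \leq 0.
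\]
Let $\phi$ be a standard cutoff function for $B^{n+1}_R(0)$ in $B^{n+1}_{2R}(0)$. Lemma~\ref{divergence_lemma} and the area bound give
\[
\int_M \phi \Phi \, \Delta G = \int_M G \, \Delta(\phi\Phi) \leq \int_M G \, (2\nabla \phi \cdot \nabla \Phi + \Phi \Delta \phi) \leq C,
\]
with $C$ independent of $R$. So $\Phi \, \Delta G$ is integrable. Since $n \geq 3$, dominated convergence shows that
\begin{equation} \label{small_curvature}
\int_{M_j \cap B^{n+1}_r(0)} \big( |\nabla w|^2 + w|A|^2 \big) \to 0 \quad \text{for every } r.
\end{equation}

Let $e \in \R^{n+1}$, $e^{\top} = e - (e \cdot \nu)\nu$, $\zeta \in C_c^1(\R^{n+1})$ and $h \in C^1(\Sp^n)$. Lemma~\ref{divergence_lemma}, applied to $\zeta h(\nu)e^{\top}$, gives
\[
\int_{M_j} h(\nu) \, e^{\top} \cdot D\zeta = -\int_{M_j} \zeta \, Ae^{\top} \cdot (\nabla h)(\nu).
\]
We conclude that
\begin{equation} \label{invariance}
\int h(\nu) \, e^{\top} \cdot D\zeta \, d\hat V = 0
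\end{equation}
in each of three situations:
\begin{enumerate}
\item[(i)] $e = e_{n+1}$;
\item[(ii)] $h$ is supported in the open upper hemisphere;
\item[(iii)] $\hat V(\R^{n+1} \times \op{spt} \nabla h) = 0$.
\end{enumerate}
For (i) and (ii) we use (\ref{small_curvature}) and $Ae_{n+1}^{\top} = \nabla w$. For (iii) we use the local $L^2$ bound on $A$ given by (\ref{stability}).

Disintegrate $\hat V$ with respect to $\nu$. Since $V$ is a cone, almost every slice is concentrated on $\nu^{\perp}$. By (ii), almost every slice over the open upper hemisphere is invariant under translations along $\nu^{\perp}$, and so it is a multiple of $\mathcal{H}^n$ on $\nu^{\perp}$. The support of $V$ has locally finite $\mathcal{H}^n$ measure, so it contains only finitely many hyperplanes through the origin. Thus $V = V^+ + V^0$, where $V^+$ is a finite sum of nonvertical hyperplanes and $V^0$ is a stationary integral cone with vertical tangent planes. By (i), $V^0$ is invariant under vertical translations. Hence $V^0 = \mathbf{C} \times \R$ for a stationary integral $(n-1)$-dimensional cone $\mathbf{C}$ in $\R^n$.

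In case (c), $V^0 = 0$. In case (a), the link of $\mathbf{C}$ is a stationary integral $1$-varifold in $\Sp^2$, which is a finite union of geodesic arcs by~\cite{AA}. This proves the lemma in these two cases.

Now consider case (b). Pass to the limit in (\ref{area}), divide by $T$, and let $T \to \infty$. We get $\int \phi \, d\|\mathbf{C}\| \leq \int_{\R^4} |D\phi|$ for $\phi \geq 0$, and hence $\|\mathbf{C}\|(B_1) \leq 2\pi^2$. So the link of $\mathbf{C}$ in $\Sp^3$ has mass at most $6\pi^2$. Let $\Sigma$ be its support.

Hiesmayr~\cite{Hiesmayr} proved that for $n \leq 6$ every tangent cone at infinity of an entire two-valued minimal graph is smoothly immersed outside a countably $(n-2)$-rectifiable set. Near an immersed point, the support of $V$ is a finite union of embedded minimal hypersurfaces, and the support of $V^0$ is the union of the vertical ones. So the non-immersed points of $V^0$ form a set of $\sigma$-finite $\mathcal{H}^2$ measure. This set is invariant under dilations and vertical translations. Therefore $\Sigma$ is an immersed minimal surface outside a compact countable subset of $\Sp^3$.

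By Lemma~\ref{divergence_lemma}, the $M_j$ are curvature varifolds. The lower semicontinuity theorem of~\cite{Hutchinson} and (\ref{stability}) give $\int |A|^2\phi^2 \, d\|V\| \leq \int |D\phi|^2 \, d\|V\|$. Take $\phi = \phi_1(|x|)\phi_2(t)$, where $\phi_2$ varies slowly and is supported so high up that $\phi$ vanishes on $V^+$. In the limit we obtain
\[
\int_{\Sigma} |A|^2 \int_0^{\infty} \phi_1^2 \, dr \leq 6\pi^2 \int_0^{\infty} (\phi_1')^2 r^2 \, dr \quad \text{for } \phi_1 \in C_c^1(0,\infty).
\]
The sharp constant in Hardy's inequality is $1/4$, so $\int_{\Sigma} |A|^2 \leq 3\pi^2/2$.

Consider the unit normal $\nu$ as a map from the orientation double cover of the immersed part of $\Sigma$ into $\Sp^3$. This is Lawson's polar map~\cite{Lawson}. It is harmonic and weakly conformal, with area element $\frac12|A|^2$. A compact countable set has zero capacity in $\Sigma$, since $\Sigma$ has quadratic area growth. Hence the polar map defines a stationary integral $2$-varifold $W$ in $\Sp^3$, whose mass is at most
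\[
3\pi^2/2 < \min\{6\pi, 2\pi^2\}.
\]

Suppose that $W \neq 0$. By monotonicity its densities are less than $3/2$. So the link of any tangent cone of $W$ is a geodesic net without junctions and with multiplicity one, that is, a great circle. By Allard's theorem, $W$ is a closed embedded minimal surface. Such a surface is a great sphere if its genus is zero~\cite{Almgren}, and has area at least $2\pi^2$ otherwise~\cite{MN}. Thus $W$ is a great sphere. But on the open set where $A \neq 0$, the polar map is an immersion whose unit normal is the position vector of $\Sigma$, and this is not locally constant. We conclude that $W = 0$, so $A \equiv 0$ on $\Sigma$.

It follows that $\Sigma$ is a finite union of great spheres, and that $\hat V$ is carried by a finite set $Z$ of normals, which we take to be minimal. By (iii), the slice of $\hat V$ over each $\xi \in Z$ is a positive multiple of $\mathcal{H}^4$ on $\xi^{\perp}$. The vertical hyperplanes have total multiplicity at most $6\pi^2/(4\pi) < 5$. Each hyperplane contributes at most two points to $Z$. A hyperplane of multiplicity one contributes only one. Indeed, near a generic point of it, Allard's theorem shows that $M_j$ is a single smooth graph over the hyperplane with a closed set of dimension at most two removed, and this is connected. So at most four points of $Z$ lie on the equator.
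\end{proof}

We next choose test functions adapted to $Z$. Let $F : \Sp^n \to \R^m$ be a smooth map, for any $m$, and let $b$ be a smooth tangent vector field on $\Sp^n$. For $\nu \in \Sp^n$ and a trace-free symmetric endomorphism $A$ of $T_{\nu}\Sp^n$, define
\[
Q_{F,b}(\nu,A) = |F|^2|A|^2 - \sum_{k=1}^m |A\nabla F_k|^2 + \op{tr}(A \, \nabla b \, A),
\]
where the derivatives are taken on the sphere. The first two terms come from the stability inequality. By (\ref{identities}), the last term equals $\op{div}(Ab(\nu))$ on $M$.

\begin{lemma} \label{duality_lemma}
Let $Z$ be as in Lemma~\ref{blowdown_lemma}. There are $F$ vanishing near $Z$, $b$, and $c > 0$ such that $Q_{F,b}(\nu,A) \geq c|A|^2$ for all $\nu \in H$ and all trace-free symmetric $A$.
\end{lemma}

\begin{proof}
Let $\mathcal{K}$ be the compact set of pairs $(\nu,A)$ with $\nu \in H$ and $|A| = 1$. The functions $Q_{F,b}$ with $F$ vanishing near $Z$ form a convex cone in $C^0(\mathcal{K})$. Suppose that this cone contains no strictly positive function. By the Hahn--Banach theorem there is a probability measure $\sigma$ on $\mathcal{K}$ with $\int Q_{F,b} \, d\sigma \leq 0$ for all such $F$ and $b$. That is,
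\begin{equation} \label{dual1}
\int \op{tr}(A \, \nabla b \, A) \, d\sigma = 0 \quad \text{for all } b,
\end{equation}
and the symmetric bilinear form
\[
\mathcal{E}(f,f') = \int (A\nabla f \cdot A\nabla f' - ff') \, d\sigma
\]
is nonnegative on smooth functions that vanish near $Z$.

Let $e$ be a unit vector and $y = \nu \cdot e$. Taking $b = \gamma(y)\nabla y$ in (\ref{dual1}) gives
\begin{equation} \label{dual2}
\int \gamma'(y) |A\nabla y|^2 \, d\sigma = \int \gamma(y) \, y \, d\sigma.
\end{equation}
Using $\gamma = 1$ and then $\gamma = y$, we see that
\begin{equation} \label{dual3}
\text{if $y$ does not change sign on $\op{spt} \sigma$, then $y = 0$ and $Ae = 0$ there.}
\end{equation}
This applies to $e = e_{n+1}$. In case (c) it is already a contradiction. In the other cases, it shows that $\sigma$ lies over the equator. Hence $\mathcal{E}$ is nonnegative on all smooth functions vanishing near the set $Z_0$ of points of $Z$ on the equator.

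In case (b), $Z_0$ has at most four points. So there is a unit vector $e \in \R^4 \times \{0\}$ with $y = \nu \cdot e \leq 0$ on $Z_0$. We claim that $y \leq 0$ on $\op{spt} \sigma$.

First we show that $\sigma$ has little mass near $Z_0$; a similar estimate is used by Luchese~\cite{Luchese1}. Let $d$ be the spherical distance to a point of $Z_0$. Since $A$ is trace-free and $|A| = 1$, we have $|A\nabla d|^2 \leq 3/4$. For $b = (d^2+\tau^2)^{-5/8} d \, \nabla d$ and small $d$, it follows that
\[
\op{tr}(A \, \nabla b \, A) \geq \Big( \frac14 \, d \cot d - \frac{3}{16} \Big) (d^2+\tau^2)^{-5/8} \geq \frac{1}{20} (d^2+\tau^2)^{-5/8}.
\]
Cut off $b$ at a fixed small radius, apply (\ref{dual1}), and let $\tau \downarrow 0$. We get $\int d^{-5/4} \, d\sigma < \infty$, and hence $\sigma(\{d < r\}) = o(r)$.

Now choose smooth functions $\gamma_{\tau}$ that vanish on $(-\infty,\tau]$, with $0 \leq \gamma_{\tau}' \leq 1$ and $\gamma_{\tau}' = 1$ on $[2\tau,\infty)$. The functions $f_{\tau} = \gamma_{\tau}(y)$ vanish near $Z_0$. By (\ref{dual2}) with $\gamma = \gamma_{\tau}$,
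\[
\lim_{\tau \downarrow 0} \mathcal{E}(f_{\tau},f_{\tau}) = \int_{\{y > 0\}} (|A\nabla y|^2 - y^2) \, d\sigma = 0.
\]
By the Cauchy--Schwarz inequality, $\mathcal{E}(f_{\tau},\chi) \to 0$ for every smooth $\chi$ vanishing near $Z_0$. Thus
\[
\int y_+ \chi \, d\sigma = \int_{\{y > 0\}} A\nabla y \cdot A\nabla \chi \, d\sigma.
\]
Let $0 \leq \chi \leq 1$ equal $1$ outside the $r$-neighborhood of $Z_0$, with $|\nabla \chi| \leq C/r$, and let $r \downarrow 0$. The right side tends to zero, so $\int y_+ \, d\sigma = 0$. This proves the claim, and (\ref{dual3}) applies to $e$ as well.

In both cases (a) and (b), $\sigma$ now lies over a great two-sphere $\Sp^2$, and on its support $A$ vanishes on the directions normal to $\Sp^2$. Being trace-free, $A$ satisfies $A^2 = \frac12 I$ on $T_{\nu}\Sp^2$. Then (\ref{dual1}) says that $\int \op{div}_{\Sp^2} b \, d\sigma = 0$ for all $b$, so the projection of $\sigma$ to $\Sp^2$ is normalized area measure. The nonnegativity of $\mathcal{E}$ becomes
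\[
2\int_{\Sp^2} f^2 \leq \int_{\Sp^2} |\nabla f|^2
\]
for all $f$ vanishing near a given finite set. A logarithmic cutoff of the constant function $1$ violates this inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem2}]
Let $F$ and $b$ be as in Lemma~\ref{duality_lemma}, and let $d$ be the spherical distance to $Z$. For $\xi \in Z$ choose a skew-symmetric matrix $J_{\xi}$ with $J_{\xi}\xi = b(\xi)$.

We first arrange that $b$ equals $b_{\xi} = J_{\xi}\nu + d \, \nabla d$ near each $\xi \in Z$. Since $J_{\xi}\nu$ is a Killing field, $\op{tr}(A \, \nabla b_{\xi} \, A) \geq \frac12|A|^2$ near $\xi$. Also $F = 0$ and $|b - b_{\xi}| \leq Cd$ near $\xi$. Replace $b$ there by $\chi(d)b_{\xi} + (1-\chi(d))b$, where $\chi$ is a smooth logarithmic cutoff that equals $1$ near $0$, has small support, and has $\sup d|\chi'(d)|$ small. The conclusion of Lemma~\ref{duality_lemma} still holds, with a smaller $c$. Fix $\rho \in (0,\pi/4)$ such that the closed caps of radius $\rho$ about the points of $Z$ are disjoint, and $F = 0$ and $b = b_{\xi}$ on each of them.

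For $s \in (0,\rho/2]$ define a Lipschitz vector field $b^s$ by $b^s = b$ outside the caps and
\[
b^s = J_{\xi}\nu + \frac{\rho}{\rho-s}(d-s)_+\nabla d \quad \text{on the cap about } \xi.
\]
On the caps, the symmetric part of $\nabla b^s$ is at least $(d-s)_+I$. Put $f = d(\nu)$, so that $|\nabla f| \leq |A|$. Almost everywhere on $M$ we then have
\begin{equation} \label{Q_lower}
Q_{F,b^s}(\nu,A) \geq c' (f-s)_+|A|^2,
\end{equation}
where $c' > 0$ is independent of $s$ and the last term of $Q_{F,b^s}$ is read as $\op{div}(Ab^s(\nu))$.

The vector field $Ab^s(\nu)$ need not vanish where $f \leq s$, but we can correct it without changing its divergence. Let $\alpha_{\xi}$ be the restriction to $M$ of the constant $2$-form $(U,U') \mapsto J_{\xi}U \cdot U'$. If $\tau_k$ is an orthonormal frame on $M$, then, since $\op{tr} A = 0$,
\[
(\op{div} \alpha_{\xi}) \cdot U = \sum_k (\nabla_{\tau_k}\alpha_{\xi})(\tau_k,U) = -J_{\xi}AU \cdot \nu = AJ_{\xi}\nu \cdot U.
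\]
Let $\alpha = \sum_{\xi} \chi_{\xi}(\nu)\alpha_{\xi}$, where $\chi_{\xi}$ is a smooth function that equals $1$ near the cap about $\xi$ and $0$ near the other caps. Define
\[
Y = Ab^s(\nu) - \op{div} \alpha.
\]
Since $\op{div} \op{div} \alpha = 0$ for every $2$-form, $\op{div} Y = \op{div}(Ab^s(\nu))$. Where $f \leq \rho$, the Killing terms in $Y$ cancel and $F(\nu) = 0$. Where $f > \rho$, we have $|Y| \leq C|A|$ and $f - s \geq \rho/2$. Hence
\[
|Y| \leq C(f-s)_+|A|, \qquad |F(\nu)| \leq C(f-s)_+ \quad \text{on } M.
\]

Let $\phi \in C_c^1(\R^{n+1})$. Apply (\ref{stability}) to each $\phi F_k(\nu)$, apply Lemma~\ref{divergence_lemma} to $\phi^2Y$, and add the results. By (\ref{Q_lower}),
\[
c' \int_M \phi^2(f-s)_+|A|^2 \leq C\int_M (f-s)_+ \big( |\nabla \phi|^2 + |A||\phi||\nabla \phi| \big).
\]
Cauchy's inequality now gives (\ref{caccioppoli}) for all $s \in (0,\rho/2]$, with a constant $\Lambda$ independent of $s$ and $\phi$.

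Let $0 < s_0 < s_1 \leq \rho/2$. By Lemma~\ref{blowdown_lemma}, the area of $\{f > s_0\} \cap B^{n+1}_{R_j}(0)$ is $o(R_j^n)$. Lemma~\ref{degiorgi_lemma} gives $f \leq s_1$ on $M \cap B^{n+1}_{R_j/2}(0)$ for all large $j$. Since $s_1$ can be arbitrarily small, $\nu$ takes all its values in the finite set $Z$. Each component of $M$ therefore lies in a hyperplane. As each component covers the connected set $\R^n \setminus \mathcal{B}$, $\tilde u$ is affine.
\end{proof}

\end{document}
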